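\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

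\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Stability groups of real-analytic CR manifolds]{Which groups are stability groups of nondegenerate real-analytic CR manifolds?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the groups that occur as the group of local automorphisms, at an arbitrary point, of a real-analytic generic submanifold which is holomorphically nondegenerate and somewhere minimal. They are exactly the linear groups cut out of their Zariski closures by finitely many exponential characters. In particular, the discrete ones are the finitely generated virtually abelian groups, and every finite-dimensional real Lie algebra occurs. For a hypersurface the group of components is virtually cyclic, and it can be infinite already in $\C^2$.
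\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\C^N$ be a real-analytic submanifold and let $p\in M$. The \emph{stability group} $\Aut(M,p)$ consists of the germs of biholomorphisms $(\C^N,p)\to(\C^N,p)$ which send $M$ into itself. It carries the inductive limit topology of the space of germs. The jet map $j^k_p$ sends it to the group $G^k(\C^N)_p$ of invertible $k$-jets, which we regard as a real linear algebraic group.

We call $M$ \emph{nondegenerate} if it is connected, generic, minimal at one point at least, and holomorphically nondegenerate (no nonzero germ of a holomorphic vector field is tangent to it). Nothing is assumed about the point $p$. A connected hypersurface in $\C^N$, $N\ge2$, is either nondegenerate or has infinite-dimensional stability groups. In $\C^2$ it is nondegenerate unless it is Levi-flat.

Our aim is to find all the groups $\Aut(M,p)$ with $M$ nondegenerate. Let $H$ be a subgroup of $GL_n(\R)$, let $\bG$ be its Zariski closure in $GL_n(\C)$, and let $\bG^\circ$ be the identity component of $\bG$. We say that $H$ is \emph{exponential-algebraic} if there are finitely many homomorphisms of algebraic groups $a_j:\bG^\circ\to\C^*$ and $u_j:\bG^\circ\to(\C,+)$ such that
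\begin{equation}\label{eq:def}
 H\cap\bG^\circ=\big\{g\in\bG^\circ(\R): a_j(g)\,e^{u_j(g)}=1\ \text{for all } j\big\}.
\end{equation}
The functions $a\,e^u$ are just the holomorphic characters of $\bG^\circ$, since its abelianization is a product of copies of $\C^*$ and $\C$. Exponential-algebraic groups are closed. Real algebraic groups are examples, and so is the group $\{x\in\R:e^{2\pi ix}=1\}$ of integer translations.

\begin{thm}\label{thm:1}
Let $M\subset\C^N$ be nondegenerate and let $p\in M$. For all large $k$, the map $j^k_p$ is an isomorphism of topological groups from $\Aut(M,p)$ onto an exponential-algebraic subgroup of $G^k(\C^N)_p$.
\end{thm}

There is no other restriction.

\begin{thm}\label{thm:2}
Every exponential-algebraic group is isomorphic, as a topological group, to $\Aut(M,p)$ for some nondegenerate $M$ of CR dimension one.
\end{thm}

\begin{cor}\label{cor:3}
In the class of nondegenerate manifolds the following hold.
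\begin{enumerate}
\item The group of components of $\Aut(M,p)$ is finitely generated and virtually abelian.
\item Every finitely generated virtually abelian group is a discrete stability group.
\item Every finite-dimensional real Lie algebra is the Lie algebra of a stability group.
\end{enumerate}
\end{cor}

Thus every crystallographic group occurs, while $SL_2(\Z)$ and the integer Heisenberg group do not. Hypersurfaces are more rigid.

\begin{thm}\label{thm:4}
If $M$ is a nondegenerate hypersurface, then the exponents $u_j$ in Theorem \ref{thm:1} can be taken to be multiples of a single one, and the group of components of $\Aut(M,p)$ is finite or contains $\Z$ with finite index. There is a nondegenerate hypersurface in $\C^2$ whose stability group is infinite and discrete.
\end{thm}

The manifolds of Theorem \ref{thm:2} have large codimension. We do not decide which of the groups allowed by Theorem \ref{thm:4} occur for hypersurfaces.

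At minimal points the structure of $\Aut(M,p)$ is known. After the Levi nondegenerate case \cite{CM}, it was studied by Zaitsev \cite{Za}, by Baouendi, Ebenfelt and Rothschild \cite{BER2}, and by Lamel and Mir \cite{LM}. The convergence theorem of Baouendi, Mir and Rothschild \cite{BMR} and the jet parametrization of Juhlin and Lamel \cite{JL1} show that, at a minimal point of a nondegenerate manifold, it is a real algebraic group.

At nonminimal points, Kowalski \cite{Ko} proved that the \emph{formal} stability group of a $1$-infinite type hypersurface in $\C^2$ is real algebraic, and Juhlin and Lamel \cite{JL2} showed that its elements converge. Ebenfelt, Lamel and Zaitsev \cite{ELZ} obtained finite jet determination for all nondegenerate hypersurfaces in $\C^2$. Kossovskiy and Shafikov \cite{KS} then found a hypersurface with a formal flow of automorphisms that diverges at all times outside a set $c\Z$. So the formal group no longer tells us which automorphisms converge, and this is the question that Theorems \ref{thm:1} and \ref{thm:2} address. Finite determination and the Lie group structure come out of our proof along the way. For merely smooth manifolds the stability group need not be a Lie group \cite{KZ}.

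Several of our tools are borrowed. The Stokes phenomenon was brought into CR geometry in \cite{KS}, and sectorial CR maps in $\C^2$ were studied by Kossovskiy, Lamel and Stolovitch \cite{KLS}. Measuring divergence by a cocycle on a circle with values in unipotent groups is the method of Malgrange and Sibuya; see \cite{BV}. Zariski closures of groups of germs are used as in Rib\'on \cite{Ri}, and the continuation of Killing fields goes back to Nomizu \cite{No}. The main step here is to show that sectorial infinitesimal automorphisms are complete. This makes the convergent automorphisms the stabilizer of a subspace in a finite-dimensional holomorphic representation.

From now on $p=0$.

\section{Preliminaries and basic definitions}

\subsection{The complexification and its Killing fields}

Let $M=\{\rho(Z,\bar Z)=0\}$ be nondegenerate, and let $\cM=\{(Z,\zeta):\rho(Z,\zeta)=0\}$ be its complexification near $0$. It contains $M=\{\zeta=\bar Z\}$ as a maximally totally real submanifold. We use holomorphic coordinates $x\in\C^m$ on $\cM$ and put $\cO=\C\{x\}$. The maps $Z,\zeta:\cM\to\C^N$ are submersions. Let $T'=\ker dZ$ and $T''=\ker d\zeta$.

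A locally biholomorphic map between open subsets of $\cM$ is \emph{admissible} if it preserves $T'$ and $T''$. A holomorphic or formal vector field $v$ is a \emph{Killing field} if $\cL v=0$, where $\cL v$ is the list of the functions $\vartheta([v,A])$. Here $A$ runs through a frame of $T'$ and $\vartheta$ through a frame of its annihilator, and likewise for $T''$. Equivalently, $vZ$ is a function of $Z$ and $v\zeta$ is a function of $\zeta$. We view these as vector fields on $\C^N$ and call them the \emph{components} of $v$. Taylor's formula gives
\begin{equation}\label{eq:quad}
 |\cL v|\lesssim |v|\,(|v|+|dv|)\qquad\text{if $\id+v$ is admissible.}
\end{equation}

We use two known facts. Outside a proper real-analytic subset, $M$ is of finite type and finitely nondegenerate \cite[Chapters I and XI]{BER1}. At such a point, formal automorphisms of $M$ are determined by their jets of some fixed order \cite{BER2}.

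Let $\cN$ be the $\cO$-module of scalar linear differential operators in $v$, modulo the submodule generated by all derivatives of the entries of $\cL v$. Let $\cN_k$ be the image of the operators of order at most $k$.

\begin{lem}\label{lem:rank}
The module $\cN$ has finite rank $r$.
\end{lem}

\begin{proof}
Let $R_\ell$ be the matrix of coefficients of the derivatives of $\cL v$ of order less than $\ell$. Let $R_{\ell,k}$ consist of the columns belonging to the $\partial^\alpha v_i$ with $|\alpha|>k$. The rank of $\cN_k$ is the number of $\partial^\alpha v_i$ with $|\alpha|\le k$, minus $\max_\ell(\operatorname{rk}R_\ell-\operatorname{rk}R_{\ell,k})$. The same expression, with the ranks taken at a point $q$, is the dimension of the space of $k$-jets of formal Killing fields at $q$.

By Baire's theorem there is a finitely nondegenerate point $q\in M$ of finite type at which all these matrices have their generic rank. The formal Killing fields vanishing to a given order at $q$ are spanned by those whose two components are conjugate. These exponentiate to formal automorphisms of $(M,q)$, so they are zero if the order is large. Hence the ranks of the $\cN_k$ are bounded.
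\end{proof}

Choose operators $e=(e_1,\dots,e_r)$ whose classes form a basis of $\cN$ over the field of meromorphic germs. For every vector field $v$ we then have
\begin{equation}\label{eq:system}
 \partial_ie(v)=A_i\,e(v)+D_i(\cL v),\qquad v=A_0\,e(v)+D_0(\cL v).
\end{equation}
The matrices $A_i$ and the differential operators $D_i$ have coefficients in $\cO[1/\Delta]$ for some nonzero $\Delta\in\cO$. The $\partial_i$ commute on $\cN$, so the system $\partial_iu=A_iu$ is integrable. The relations $\cL(A_0e)=0$ and $e(A_0e)=e$ hold in the localized module. Thus, off $\{\Delta=0\}$, the map $v\mapsto e(v)$ identifies the Killing fields with the solutions of this system. It also follows that the formal Killing fields at $0$ form a space of dimension at most $r$.

We need a substitute for $\Delta$ which is invariant. Fix $k_0$, at least the order of $e$, and let $\cJ\subset\cO$ be the annihilator of the torsion module $\cN_{k_0+1}/\cN_{k_0}$. Let $|\cJ|$ be the largest modulus of a finite set of generators, and let $\nu$ be the least order of an element of $\cJ$.

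\begin{lem}\label{lem:J}
On $U=\{|\cJ|>0\}$, germs of Killing fields continue along all paths and satisfy
\begin{equation}\label{eq:J}
 |j^\ell v|\le C_\ell\,|\cJ|^{-C_\ell}\,|j^{k_0}v|\qquad(\ell\ge0).
\end{equation}
The linear part of a formal automorphism of $(\cM,0)$ preserving $T'$ and $T''$ preserves the space of initial forms of degree $\nu$ of elements of $\cJ$.
\end{lem}

\begin{proof}
Where a generator $a$ of $\cJ$ does not vanish, the $k_0$-jet of a Killing field satisfies a linear total differential system with coefficients in $a^{-1}\cO$. Differentiation gives \eqref{eq:J}. Integration along rays extends a germ to any convex set on which $a\ne0$, and the extension is a Killing field by the identity theorem.

A formal automorphism as in the statement acts on $\C[[x]]\otimes\cN$ and preserves its filtration. Since $\C[[x]]$ is flat over $\cO$, it preserves the ideal $\cJ\C[[x]]$.
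\end{proof}

\subsection{The Zariski closure of the stability group}

Identify $h\in\Aut(M,0)$ with the pair $(h(Z),\bar h(\zeta))$. Let $\bG_k$ be the Zariski closure of the $k$-jets of these pairs in $G^k(\C^N)_0\times G^k(\C^N)_0$, the complexification of the real jet group. The projections $\bG_{k+1}\to\bG_k$ are onto. Their inverse limit $\bG$ consists of pairs of formal maps $(g'(Z),g''(\zeta))$. These preserve $\cM$, since preserving it to a given order is an algebraic condition. We regard them as formal automorphisms of $\cM$ preserving $T'$ and $T''$. As $Z$ and $\zeta$ are submersions, a pair is determined by its restriction to $\cM$, and converges if that restriction does.

The inverse limit $\fg$ of the Lie algebras consists of formal Killing fields, so $\dim\bG_k\le r$. The kernel of $\bG_{k+1}\to\bG_k$ is a vector group, and is therefore trivial for large $k$. For such $k$ we identify $\bG$ with the algebraic group $\bG_k$. All Taylor coefficients are regular functions on $\bG$. The involution $(g',g'')\mapsto(\bar g'',\bar g')$ defines its real structure, and $\Aut(M,0)$ is the set of convergent real points of $\bG$.

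\subsection{Statement of the main technical result}

Let $\bH$ be the group of convergent elements of $\bG^\circ$. It is Zariski dense in $\bG^\circ$ and stable under conjugation.

\begin{thm}\label{thm:tech}
The group $\bH$ is the common kernel of finitely many holomorphic characters $\chi_j=a_je^{u_j}$ of $\bG^\circ$. If $M$ is a hypersurface, the $u_j$ are multiples of one additive character defined over $\R$.
\end{thm}

\section{Automorphisms over sectors}\label{sec:horn}

After a generic linear change of coordinates we have $x=(t,y)\in\C\times\C^{m-1}$, where $\Delta(t,0)\not\equiv0$ and some initial form of degree $\nu$ of $\cJ$ is nonzero on the $t$-axis. Let $I$ be a proper closed arc of the circle, possibly a point. A \emph{horn over $I$} is a set
\[
 \{0<|t|<\epsilon,\ \arg t\in I',\ |y|<|t|^{c}\},
\]
where $I'\supset I$ is an open arc and $c\ge2$. Objects that agree on a smaller horn over $I$ are identified. Estimates refer to $t\to0$, and $C$ denotes a large exponent which may change from line to line.

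Each horn contains a smaller one, all of whose points are centers of polydiscs of radius $|t|^C$ lying in the first. A holomorphic function $f$ on a horn is \emph{asymptotic} to $\hat f\in\C[[x]]$ if $f-j^K\hat f=O(|t|^{K+1})$ for every $K$. It is \emph{flat} if $\hat f=0$. By Cauchy's estimates, $\hat f$ is unique and the relation may be differentiated on a smaller horn.

On a thin horn $|\Delta|\ge|t|^C$. The Killing fields on it form a Lie algebra $\fs_I$ of dimension $r$, and $v\mapsto e(v)(x)$ identifies $\fs_I$ with $\C^r$ at each point $x$. Write $\|\cdot\|_\varrho$ for the supremum on the polydisc of radius $\varrho$ about $x$. By \eqref{eq:system}, Cauchy's estimates and Gronwall's inequality, every holomorphic vector field satisfies
\begin{equation}\label{eq:basic}
 \|v\|_{\varrho'}\le|t|^{-C}\big(|e(v)(x)|+(\varrho-\varrho')^{-C}\|\cL v\|_\varrho\big),\qquad 0<\varrho'<\varrho\le|t|^C.
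\end{equation}

Let $\fk_I\subset\fs_I$ be the subalgebra of fields $X$ asymptotic to some $\hat X\in\fg$, and let $\fn_I$ be its ideal of flat fields. A \emph{realization} of $g\in\bG^\circ$ over $I$ is an admissible map, defined on a horn over $I$, which is asymptotic to $g$.

\begin{lem}\label{lem:onto}
The map $\fk_I\to\fg$ is onto for all sufficiently short arcs $I$.
\end{lem}

\begin{proof}
For $\hat X\in\fg$, the series $e(\hat X)(t,0)$ solves the meromorphic system $u'=A_1(t,0)u$. By the asymptotic existence theorem \cite[Chapter 7]{PS}, a formal power series solution of such a system is the asymptotic expansion of a true solution on a small sector about any given direction. Let $X$ be the corresponding Killing field. For $v=X-j^K\hat X$ we have $\cL v=O(|t|^K)$ and $e(v)(t,0)=O(|t|^{K-k_0})$. By \eqref{eq:basic}, $X$ is asymptotic to $\hat X$. Apply this to a basis of $\fg$ and use the compactness of the circle.
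\end{proof}

\begin{lem}\label{lem:flat}
The Lie algebra $\fn_I$ is nilpotent. If $\varphi$ realizes $g$, then $X\mapsto\varphi\circ\exp X$ is a bijection from $\fn_I$ onto the set of realizations of $g$ over $I$.
\end{lem}

\begin{proof}
For $X\in\fk_I$, let $T_x$ be the matrix of $\ad X$ on $\fs_I$ in the coordinates $e(\cdot)(x)$. Its eigenvalues do not depend on $x$. If $X$ is flat, then $T_x$ is flat by \eqref{eq:basic}, so the eigenvalues vanish. Engel's theorem gives the first assertion.

A flat field has a flow on a smaller horn. If $\varphi'$ also realizes $g$, then $\varphi^{-1}\circ\varphi'$ realizes the identity. So we must show that a realization $\eta$ of the identity equals $\exp X$ for exactly one $X\in\fn_I$.

Fix $x=(t,0)$ and $\varrho=|t|^{C_1}$ with $C_1$ large. Let $X_u\in\fs_I$ be the field with $e(X_u)(x)=u$. For $C_2$ large, the map
\[
 F(u)=e\big(\exp(-X_u)\circ\eta-\id\big)(x)
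\]
is defined for $|u|\le|t|^{C_2}$. There $dF=-1+O\big(|t|^{-C}(|u|+\|\eta-\id\|_\varrho)\big)$, with $C$ independent of $C_2$. Hence $F$ has exactly one zero $u$ in this ball, and $|u|\le2|F(0)|$ is flat in $t$.

Put $v=\exp(-X_u)\circ\eta-\id$ and $b_j=\|v\|_{\varrho(1+2^{-j})/2}$. Since $e(v)(x)=0$, the estimates \eqref{eq:quad} and \eqref{eq:basic} give
\[
 b_{j+1}\le|t|^{-C}2^{Cj}\,b_j^2 .
\]
As $b_0$ is flat, $b_j\to0$ when $t$ is small. Thus $\eta=\exp X_u$ near $x$. The same field then solves $F=0$ at nearby points of the axis. By uniqueness it is independent of $t$, and by \eqref{eq:basic} it is flat. The uniqueness of the zero also gives the injectivity of $\exp$.
\end{proof}

The flow of a field $X\in\fk_I$ which is not flat may leave every horn almost at once. The next lemma shows that it can nevertheless be continued, with the expected asymptotics.

\begin{lem}\label{lem:flow}
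Let $\varphi$ realize $g$, and let $B\subset\fk_I$ be a ball about $0$. There are realizations $\varphi_X$ of $g\circ\exp\hat X$, $X\in B$, defined on a common horn and holomorphic in $(X,x)$, such that $\varphi_X=\varphi\circ\exp X$ near any given point when $X$ is close enough to $0$.
\end{lem}

\begin{proof}
Fix a thin horn $W$ and a large integer $K$. Below, the radius $\epsilon$ and the implied constants may depend on $K$, but the exponents $C$ do not. Let $Y_X$ be the Taylor polynomial of degree $K$ of $g_*\hat X$, and put $\Phi_X=\exp(Y_X)\circ\varphi$. This map agrees with $g\circ\exp\hat X$ to order $K$. By Lemma \ref{lem:J},
\[
 |\cJ|\circ\Phi_X\gtrsim|t|^\nu\qquad\text{on }B\times W.
\]
Since $B\times W$ is simply connected, Killing fields can be continued along the map $(X,x)\mapsto\Phi_X(x)$.

For $0\le s\le1$, continue $\varphi_*X$ to $\Phi_{sX}(x)$ and pull it back by $\Phi_{sX}$. This gives a field $V_s$ on $W$, holomorphic in $X$. With $Y=\varphi^*Y_X$ we have
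\[
 V_0=X,\qquad\partial_sV_s=[Y,V_s],\qquad Y-X=O(|t|^{K-C}),
\]
the last also for any fixed number of derivatives. We claim that
\begin{equation}\label{eq:claim}
 V_s-X=O(|t|^{K-C}).
\end{equation}

Fix $x\in W$ and put $u(s)=e(V_s-X)(x)$. The field $V_s$ preserves $\Phi_{sX}^*T'$ and $\Phi_{sX}^*T''$. These bundles differ from $T'$ and $T''$ by $O(|t|^{K-C})$, again with derivatives. Together with \eqref{eq:J} this gives, for fixed $\ell$,
\[
 |j^\ell(\cL V_s)|\lesssim|t|^{K-C}|j^{\ell+1}V_s|\lesssim|t|^{K-C}|j^{k_0}V_s|\qquad\text{at }x.
\]
On the other hand, \eqref{eq:system} bounds $|j^{k_0}V_s|$ by $|t|^{-C}(|e(V_s)|+|j^\ell(\cL V_s)|)$ for a suitable $\ell$. For large $K$ the last term can be absorbed. So any fixed jet of $V_s$ at $x$ is $O(|t|^{-C}(1+|u|))$, and any fixed jet of $\cL V_s$ is $O(|t|^{K-C}(1+|u|))$.

Let $X_{u}\in\fs_I$ satisfy $e(X_u)(x)=u(s)$. By \eqref{eq:system}, any fixed jet of $V_s-X-X_u$ at $x$ is $O(|t|^{K-C}(1+|u|))$. Since $[X,X]=0$, we obtain
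\[
 u'=T_xu+O\big(|t|^{K-C}(1+|u|)\big),\qquad u(0)=0,
\]
where $T_x$ is the matrix of $\ad X$ used above. Its norm is $O(|t|^{-C})$, \emph{but its eigenvalues are bounded independently of $x$}. Putting it in triangular form by a unitary matrix, we see that
\[
 \|e^{sT_x}\|\lesssim(1+\|T_x\|)^{r}\lesssim|t|^{-C}.
\]
Duhamel's formula gives $u=O(|t|^{K-C})$, and \eqref{eq:claim} follows.

For large $K$, the equation $\partial_s\eta_s=(V_s-Y)\circ\eta_s$, $\eta_0=\id$, therefore has a solution on a smaller horn, and $\eta_s=\id+O(|t|^{K-C})$. Only the radius of that horn depends on $K$. Put $\varphi_X=\Phi_X\circ\eta_1$. The curves $s\mapsto\Phi_{sX}(\eta_s(x))$ are integral curves of the continuation of $\varphi_*X$. Hence $\varphi_X=\varphi\circ\exp X$ near $x$ for small $X$. By the identity theorem, $\varphi_X$ is admissible and independent of $K$. Since $K$ is arbitrary, it is asymptotic to $g\circ\exp\hat X$.
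\end{proof}

Let $I$ be short, and let $\bK_I$ be the simply connected complex Lie group with Lie algebra $\fk_I$. As usual for groups of transformations, we reverse the bracket of vector fields. Let $\widetilde\bG$ be the universal cover of $\bG^\circ$. The map $X\mapsto\hat X$ integrates to a surjection $\bK_I\to\widetilde\bG$. Its kernel $\bN_I$ is connected and has Lie algebra $\fn_I$.

\begin{prop}\label{prop:action}
The group $\bK_I$ acts on the right on the set of all realizations over $I$, compatibly with restriction to smaller arcs. If $\tilde g\in\widetilde\bG$ lies over $g$, then $\kappa\mapsto\id\cdot\kappa$ is a bijection from the fiber of $\bK_I$ over $\tilde g$ onto the realizations of $g$. Moreover $\exp:\fn_I\to\bN_I$ is bijective, so $\bN_I$ is a unipotent algebraic group.
\end{prop}

\begin{proof}
Consider families of realizations $\varphi_\kappa$, indexed by an open subset of $\bK_I$, which locally in $\kappa$ are holomorphic on a common horn and which satisfy
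\[
 \frac{d}{ds}\Big|_{s=0}\varphi_{\kappa\exp sX}=d\varphi_\kappa(X)\qquad(X\in\fk_I).
\]
This equation determines the Taylor series in $\kappa$. So a family on a connected set is determined by one member.

Fix a small ball $B$. For any $\kappa_0$ and any $\varphi$, Lemma \ref{lem:flow} gives a family $\kappa_0\exp X\mapsto\varphi_X$ on $\kappa_0\exp B$. Indeed, the equation holds near a given point for small $X$, because there $\fk_I$ generates a local action of $\bK_I$. It then holds throughout by the identity theorem. As $B$ does not depend on $\varphi$, the families form a locally constant sheaf on the simply connected group $\bK_I$.

Let $\varphi\cdot\kappa$ be the value at $\kappa$ of the family equal to $\varphi$ at the identity. By uniqueness this is an action, it commutes with restriction, and $\varphi\cdot\exp X=\varphi\circ\exp X$ for flat $X$. Since $\exp B$ generates $\bK_I$, the map $\id\cdot\kappa$ realizes the image of $\kappa$ in $\bG^\circ$. The exponential map of the connected nilpotent group $\bN_I$ is onto, so the remaining assertions follow from Lemma \ref{lem:flat}.
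\end{proof}

\section{Manifolds with prescribed stability groups}

Call a finite set $\cV$ of nonzero real-analytic vector fields on $(\R^n,0)$ \emph{spanning} if it spans the tangent space at generic points. Its \emph{centralizer} is the group of real-analytic germs of diffeomorphisms of $(\R^n,0)$ preserving each of its members.

\subsection{From vector fields to CR manifolds}

\begin{prop}\label{prop:CR}
If $\cV$ is spanning, there is a nondegenerate $M\subset\C\times\C\times\C^n$ of CR dimension one such that $\Aut(M,0)$ consists of the maps $(z,w_0,w')\mapsto(z,w_0,\phi(w'))$ with $\phi$ in the centralizer of $\cV$.
\end{prop}

\begin{proof}
Add a real variable $x_0$, and let $V_1=\partial_0$, $V_2=x_0\partial_0$, $V_3,\dots,V_J$ list these two fields and the members of $\cV$. Put
\[
 p_j(z)=\Re\big(z^{J+j}\bar z^{J+1-j}\big),\qquad P(z)=\sum_{j=1}^Jp_j(z)V_j .
\]
Each $p_j$ has degree $d=2J+1$ and is divisible by $z\bar z$. Extend the $V_j$ holomorphically and let
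\[
 M=\big\{\big(z,\exp(iP(z))(x)\big):z\in\C,\ x\in\R^{n+1}\big\}
\]
near $0$. Then $M$ is a graph $\Im w=\Theta(z,\bar z,\Re w)$, where $\Theta=\sum p_jV_j+O(|p|^2)$ is analytic in $(p,\Re w)$. In particular $\Theta$ vanishes when $z=0$ or $\bar z=0$. The maps in the statement preserve $M$.

In the coordinates $(z,x=\Re w)$, the vector-valued Levi form is a nonzero multiple of $P_{z\bar z}+O(|z|^{2d-2})$. It is not identically zero and the CR dimension is one, so $M$ is holomorphically nondegenerate. At $(0,x)$ the brackets of length $d$ produce all the vectors $V_j(x)$, so $M$ is minimal there for generic $x$.

The Levi form vanishes to order at least $d-2$ along $\{z=0\}$. It does so nowhere else near $0$, because $\partial_z^J\partial_{\bar z}^{J-2}$ applied to its $x_0$-component gives $c\bar z+o(|z|)$ with $c\ne0$. So any automorphism $F=(f,g)$ preserves $\{0\}\times\R^{n+1}$. That is, $f(0,w)=0$ and $\phi=g(0,\cdot)$ is real. Setting $\bar z=0$ in the complexified mapping equation gives $g(z,w)=\phi(w)$.

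Let $\lambda(x)=f_z(0,x)$. The terms of degree $d$ in $(z,\bar z)$ give
\[
 d\phi(V_j)=\lambda^{J+j}\bar\lambda^{J+1-j}\,V_j\circ\phi .
\]
The case $j=1$ shows that $\lambda$ is real. Hence $\phi^*V_j=\kappa V_j$ for all $j$, with $\kappa=\lambda^{-d}$. For $V\in\cV$, the relation $[\kappa\partial_0,\kappa V]=0$ yields $\partial_0\kappa=V\kappa=0$, so $\kappa$ is constant. The relation $[V_1,V_2]=V_1$ then yields $\kappa=1$. Thus $\lambda=1$ and $\phi$ preserves every $V_j$. It therefore fixes $x_0$ and acts on the other variables by an element of the centralizer of $\cV$.

After composing with $(z,\phi^{-1}(w))$ we may assume that $F=(f,w)$. If $f\ne z$, write $f=z+b(w)z^l+O(z^{l+1})$ with $l\ge2$ and $b\ne0$. The terms of degree $d+l-1$ give $\Re(b(x)z^lP_z)=0$. The coefficient of $z^{2J+l-1}\bar z$ in this expression is a nonzero multiple of $bV_J$, a contradiction.
\end{proof}

\subsection{Vector fields with a prescribed centralizer}

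We use Euler's divergent series $E(\tau)=\sum_{n\ge0}n!\,\tau^{n+1}$. It satisfies $\tau^2E'=E-\tau$, and for every $u\in\C$,
\begin{equation}\label{eq:euler}
 E\Big(\frac{\tau}{1-u\tau}\Big)-e^uE(\tau)\quad\text{converges.}
\end{equation}
Indeed, the Borel transform $\tau^{n+1}\mapsto\sigma^n/n!$ takes this series to $(e^{u\sigma}-e^u)/(1-\sigma)$, an entire function of exponential type.

\begin{prop}\label{prop:fields}
Every exponential-algebraic group $H$ is isomorphic to the centralizer of a spanning set. The isomorphism is a homeomorphism for the topology of $k$-jets, $k\ge1$.
\end{prop}

\begin{proof}
Let $\chi_j=a_je^{u_j}$ be the characters in \eqref{eq:def}, and put $G=\bG(\R)\subset GL_n(\R)$. We construct fields whose formal symmetries include $G$, and whose convergent symmetries are the elements of $H$.

\textbf{Step 1: a representation.} Choose representatives $h_i\in H$ of the cosets of $\bG^\circ(\R)$ in $G$. For $g\in G$ write $h_ig=g_ih_{i'}$ with $g_i\in\bG^\circ(\R)$. Then
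\begin{equation}\label{eq:member}
 g\in H\iff\chi_j(g_i)=1\ \text{for all } i,j.
\end{equation}
Let $S$ be the set of pairs $s=(j,i)$, and write $s'=(j,i')$. We let $G$ act linearly on $\R\times(\C^3)^S$, with coordinates $t,\alpha_s,\beta_s,\mu_s$, by $t\circ g=t$ and
\[
 \alpha_s\circ g=a_j(g_i)\alpha_{s'},\qquad\beta_s\circ g=a_j(g_i)^{-1}\beta_{s'},\qquad\mu_s\circ g=\mu_{s'}+u_j(g_i)\,t .
\]
Let $W_0$ be the sum of this representation and $\R^n$. Then $G$ is a real algebraic subgroup of $GL(W_0)$. By Chevalley's theorem \cite[5.1]{Bo} it is the stabilizer of a line $\R\omega_0$ in a sum of mixed tensor spaces. Let $c$ be its character on this line, and let $G$ act on $W=W_0\oplus\R\varepsilon_1\oplus\R\varepsilon_2$, through $c^{-1}$ and $c/\det$ on the new summands. Now $G\subset SL(W)$ is the stabilizer in $GL(W)$ of a tuple of tensors $\omega$, made of the three projections, $\omega_0\otimes\varepsilon_1$ and a volume form.

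\textbf{Step 2: fields with centralizer $G$.} Let $G$ act on the space $\mathcal B=\operatorname{End}(W)$ of matrices $y$ by left multiplication. We read $t,\alpha_s,\beta_s,\mu_s$ from the first column of $y$. For large $l$, the functions $\det y$,
\[
 D=t^3\prod_s|\alpha_s\beta_s|^2,
\]
and the components of $(\det y)^l\,y^{-1}\omega$ are invariant polynomials. Let $\cV_0$ consist of a basis of the fields $y\mapsto yA$, together with the nonzero products of one of them with each of these polynomials.

A germ preserving the fields $yA$ has the form $y\mapsto gy$ near an invertible matrix, and hence everywhere. If it preserves the polynomials too, then $g\in G$. So $\cV_0$ has centralizer $G$. The same holds for $D\cV_0$, because $D$ is the ratio of two of its members.

\textbf{Step 3: the extension.} Put
\[
 \tau_s=\frac{t^2}{1-t\mu_s},\qquad F_s=\alpha_se^{-1/\tau_s},\qquad\psi_s=\alpha_sE(\tau_s).
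\]
Then $F_s\circ g=\chi_j(g_i)F_{s'}$, so $G$ permutes the rational forms $d\log F_s$. On $\mathcal B\times\C^S$, with fiber coordinates $\xi_s$, introduce the formal coordinates $\eta_s=\xi_s-\psi_s$. Extend $g\in G$ to a formal map $\hat g$ by $\eta_s\circ\hat g=\eta_{s'}$.

Let $\cV$ consist of two kinds of real vector fields. The first are the vertical fields
\[
 \dot\eta_s=(\alpha_s\beta_s)^l\qquad\text{and}\qquad\dot\eta_s=i(\alpha_s\beta_s)^l,\qquad0\le l<|S|.
\]
By Vandermonde's determinant they span the fiber at generic points. The second are the lifts of the fields $DV$, $V\in\cV_0$, given by $\dot\eta_s=D\,(V\log F_s)\,\eta_s$. Euler's equation turns this into
\[
 \dot\xi_s=D\,(V\log F_s)\,\xi_s-D\,\alpha_s\,\frac{V\tau_s}{\tau_s},
\]
which is analytic at $0$. Thus $\cV$ is a spanning set, and every $\hat g$ preserves it.

Let $\Phi$ be in the centralizer of $\cV$. It preserves the vertical distribution, so it covers an element $g$ of the centralizer $G$ of $D\cV_0$. The formal map $\hat g^{-1}\circ\Phi$ covers the identity and sends $\eta_s$ to $\eta_s+b_s$, say. The vertical fields show that $b_s$ is a series on $\mathcal B$. The lifted fields show that $db_s=b_s\,d\log F_s$. In particular $t^3\partial_tb_s=(2-t\mu_s)b_s$, and the lowest power of $t$ gives $b_s=0$. Hence $\Phi=\hat g$.

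Finally, with $a=a_j(g_i)$, $u=u_j(g_i)$ and $\tau=\tau_{s'}$,
\[
 \xi_s\circ\hat g=\xi_{s'}+\alpha_{s'}\Big[a\,E\Big(\frac{\tau}{1-u\tau}\Big)-E(\tau)\Big].
\]
By \eqref{eq:euler} this converges exactly when $ae^u=1$. By \eqref{eq:member}, the centralizer is $\{\hat g:g\in H\}$. The jets of $\hat g$ are continuous in $g$, and $g$ is read from the linear part.
\end{proof}

\subsection{An example in $\C^2$}

\begin{example}\label{ex}
Let $S=\{|\xi_1|^2+|\xi_2|^2=|\xi_0|^2\}\subset\mathbb P^2$ be the sphere. The matrices
\[
 Q_0=\begin{pmatrix}0&0&0\\0&0&0\\0&0&i\end{pmatrix},\qquad
 Q_1=\frac14\begin{pmatrix}0&1&0\\1&0&1\\0&-1&0\end{pmatrix}
\]
generate projective flows preserving $S$. Hence the real flow of the holomorphic field
\[
 \Xi=t^2\partial_t+Q_0+tQ_1
\]
on $\C\times\mathbb P^2$ preserves $\R\times S$. At $o=(0,[1:0:1])$ the field $\Xi$ is nonzero and $i\Xi$ is transverse to $S$. Let $\pi:(\C\times\mathbb P^2,o)\to(\C^2,0)$ be the projection onto the local space of complex orbits. Its restriction to $\R\times S$ has constant rank $3$, so $M=\pi(\R\times S)$ is a real-analytic hypersurface. For real $t\ne0$, the map $\pi$ is locally biholomorphic on $\{t\}\times\mathbb P^2$ and sends $S$ into $M$. So $M$ is nondegenerate.

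The real orbit of $o$ has period $2\pi$. The time $2\pi$ map of $\Xi$ therefore descends to an automorphism $h\in\Aut(M,0)$, the Poincar\'e return map. If $h^n=\id$, the time $2\pi n$ map moves each point near $o$ along its local orbit, by a small complex time $s$. Comparing the $t$-components $t/(1-2\pi nt)$ and $t/(1-st)$, we get $n=0$. So $h$ has infinite order.

We show that $(M,0)$ has no infinitesimal automorphisms. Let $X$ be a holomorphic field whose real part is tangent to $M$. Its pullbacks $X_t$ to the slices $\{t\}\times\mathbb P^2$ depend meromorphically on $t$, and form a field commuting with $\Xi$. For real $t\ne0$, $X_t$ is an infinitesimal automorphism of a piece of the sphere, hence projective. So $X_t$ is given for all $t$ by a traceless meromorphic matrix $B(t)$, and
\[
 t^2B'=[Q_0+tQ_1,B].
\]
This equation continues $B$ to $\C^*$. In the Hilbert--Schmidt norm $\|\ad Q_1\|\le3/4$, so $B=O(|t|^{3/4})$ at infinity. Thus $B=\sum_{j=0}^qB_jt^{-j}$. If $q\ge1$, then
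\[
 [Q_0,B_q]=0,\qquad-qB_q=[Q_1,B_q]+[Q_0,B_{q-1}].
\]
Since $\ad Q_0$ is skew-adjoint, pairing with $B_q$ gives $q|B_q|^2\le\frac34|B_q|^2$. Hence $B$ is constant and commutes with $Q_0$ and $Q_1$. It then has the last basis vector as an eigenvector, and that vector is cyclic for $Q_1$. So $B$ is scalar, and therefore zero.
\end{example}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:tech}}

The proof has four steps. We first express convergence as a gluing condition, then turn this into a linear condition, and then extract the characters. The last step concerns hypersurfaces.

\textbf{Step 1: gluing.} Divide the circle into at least three short closed arcs $I_j$, indexed cyclically, with $I_j\cap I_{j+1}=\{\theta_j\}$. We claim that $g\in\bG^\circ$ converges if and only if it has realizations over the $I_j$ which agree over the $\theta_j$.

A convergent $g$ realizes itself. Conversely, such realizations glue to a holomorphic map $\varphi$ on a set $\{0<|t|<\epsilon,\ |y|<|t|^c\}$. Each function $\partial_y^\alpha\varphi(t,0)$ is bounded, so it extends over $t=0$, with Taylor series $\partial_y^\alpha g(t,0)$. Cauchy's estimates on $|t|=\epsilon/2$ bound it by $\alpha!\,C^{|\alpha|+1}$. Hence $g$ converges.

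\textbf{Step 2: a linear representation.} Let $\bP$ be the group of tuples $\kappa=(\kappa_j)\in\prod\bK_{I_j}$ whose members have the same image in $\widetilde\bG$. It is an extension of $\widetilde\bG$ by $\bN=\prod\bN_{I_j}$, and so is connected. It acts on the right on $\bX=\prod\bN_{\theta_j}$ by
\[
 (n_j)\cdot\kappa=(\kappa_j^{-1}n_j\,\kappa_{j+1}),
\]
the products being taken in $\bK_{\theta_j}$. Let $O=1\cdot\bN$. By Step 1 and Proposition \ref{prop:action}, the image of $\kappa$ in $\bG^\circ$ converges if and only if some element of $\bN\kappa$ fixes $1$. Since $\bN$ is normal, this means that $O\cdot\kappa=O$.

The unipotent group $\bN$ acts algebraically on the affine space $\bX$. Its orbits are therefore Zariski closed \cite[4.10]{Bo}. Each $\kappa$ acts as an automorphism of the group $\bX$ followed by a translation. In exponential coordinates these are polynomial maps of bounded degree, depending holomorphically on $\kappa$. So a finite set of generators of the ideal of $O$ lies in a finite-dimensional $\bP$-invariant space $W$ of polynomials. The condition $O\cdot\kappa=O$ says that $\kappa$ preserves the subspace of $W$ which vanishes on $O$.

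Let $\mathbf R_1$ be the Zariski closure of the image of $\bP$ in $GL(W)$. The Zariski closure $\mathbf R_0$ of the image of $\ker(\bP\to\bG^\circ)$ is normal in $\mathbf R_1$. It preserves our subspace, because the identity converges. With $\mathbf R=\mathbf R_1/\mathbf R_0$, we obtain a holomorphic homomorphism $\sigma:\bG^\circ\to\mathbf R$ and an algebraic subgroup $\mathbf L\subset\mathbf R$ such that
\[
 \bH=\sigma^{-1}(\mathbf L).
\]

\textbf{Step 3: the characters.} Let $\Gamma\subset\bG^\circ\times\mathbf R$ be the graph of $\sigma$, and let $\bE$ be its Zariski closure. A connected complex linear Lie group has the same commutator subgroup as its Zariski closure \cite[7.9]{Bo}. So $[\bE,\bE]\subset\Gamma$. The kernel $\mathbf Z$ of $\bE\to\bG^\circ$ is then central, since $[\bE,\mathbf Z]\subset\mathbf Z\cap\Gamma=\{1\}$.

The algebraic group $\bF=\bE\cap(\bG^\circ\times\mathbf L)$ projects onto $\bG^\circ$, because its image is closed and contains the dense subgroup $\bH$. Thus $\bE=\bF\mathbf Z$, and so $[\bE,\bE]\subset\bF$. It follows that $\bE/\bF$ is a product of copies of $\C^*$ and $\C$, and that $\bH$ is the kernel of the holomorphic homomorphism
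\[
 \bG^\circ\cong\Gamma\longrightarrow\bE/\bF .
\]
Holomorphic homomorphisms $\bG^\circ\to\C$ are algebraic, so those vanishing on $\bH$ are trivial. The remaining components are the required characters $\chi_j$.

\textbf{Step 4: hypersurfaces.} Let $\fu\subset\fg$ be the Lie algebra of the unipotent radical of $\bG^\circ$.

\begin{lem}\label{lem:hyp}
Let $M$ be a hypersurface. For a suitable $e$ and a generic axis, there is a linear form $c$ on $\fu$ such that $\ad X$ is nilpotent on $\fs_I$ whenever $X\in\fk_I$, $\hat X\in\fu$ and $c(\hat X)=0$.
\end{lem}

\begin{proof}
By holomorphic nondegeneracy, a Killing field at a point of $M$ is determined by either of its components. We may therefore take for $e$ suitable $\zeta$-derivatives of $v\zeta$. Suitable $Z$-derivatives of $vZ$ form a second basis. We choose the axis so that the change of basis is invertible along it for small $t\ne0$, and so that it is not tangent to the hyperplane $T'\oplus T''$.

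The fibers of $\zeta$ through the axis sweep out a submanifold which $Z$ maps biholomorphically onto $(\C^N,0)$. We obtain coordinates $(z,w)$ on $\C^N$ in which the fiber through $(t,0)$ is $\{w=t\}$. For $V\in\fs_I$, the vector $e(V)$ is constant on these fibers. So \eqref{eq:system} gives
\[
 VZ=\Lambda(z,w)\,u(w),\qquad u(w)=e(V)(w,0),\qquad u'=A(w)u,
\]
with meromorphic matrices $\Lambda$ and $A$.

Let $\hat X\in\fu$, and let $Y$ be its $Z$-component. The linear part $Y_1$ of $Y$ is nilpotent. Since $\bG$ preserves $\{\zeta=0\}$, we have $Yw=wb$ for a formal series $b$, and $b(0)=0$. Along the axis, the matrix $T_x$ of $\ad X$ has an asymptotic expansion $T(w)$ over $\C((w))$. It has the same eigenvalues as $\ad X$ and takes formal solutions of $u'=Au$ to solutions. Take $Z$-components of $[X,V]$ and pass to asymptotic expansions. This gives, column by column,
\begin{equation}\label{eq:T}
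 [Y,\Lambda]+wb\,\Lambda A=\Lambda T .
\end{equation}

By the formal classification of linear systems \cite[Chapter 3]{PS}, every nonzero system over $\C((w))$ has a solution $e^{q}w^\mu u_0$. Here $u_0\ne0$ is a Laurent series in some $w^{1/l}$, and $q$ is a polynomial in $w^{-1/l}$ without constant term. Only finitely many $q$ occur. Applying this to $\ker(T-\lambda)$, we see that every eigenvalue $\lambda$ of $T$ has an eigenvector of this form. Every $q$ that occurs belongs to such an eigenvector, since $T$ preserves the finite-dimensional space of these solutions with given $q$ and $\mu$.

For such an eigenvector put $V_0=\Lambda u_0$. The second basis recovers a solution $u$ from derivatives of $\Lambda u$, so $V_0\ne0$. By \eqref{eq:T},
\[
 [Y,V_0]=\big(\lambda-b\,(wq'+\mu)\big)V_0 .
\]
Give $z$ and $w$ weight one. The bracket with $Y$ does not lower orders. Hence $\operatorname{ord}b\ge\varrho$, where $\varrho\ge0$ is the largest pole order of the $q$ that occur. The initial form $V_1$ of $V_0$ is rational in $(z,w^{1/l})$ and satisfies $[Y_1,V_1]=(\lambda-\kappa)V_1$, where $\kappa$ is the part of $b\,wq'$ of degree zero.

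Along a generic orbit $s\mapsto e^{sY_1}x$ the coordinate $w$ is constant. So $e^{-sY_1}V_1(e^{sY_1}x)$ is a nonzero rational function of $s$, and its logarithmic derivative $\lambda-\kappa$ is a polynomial in $s$. This forces $\kappa=\lambda$.

If $\varrho=0$, all eigenvalues therefore vanish. If $\varrho>0$, take $q$ of pole order $\varrho$. Since $\kappa$ is constant, the part of $b$ of degree $\varrho$ is $c(\hat X)w^\varrho$, with $c$ linear in $\hat X$. If $c(\hat X)=0$, then $\kappa=0$ for every $q$, and again all eigenvalues vanish.
\end{proof}

Carry out Steps 1--3 with the choices of the lemma. Let $\hat X\in\fu$ satisfy $c(\hat X)=0$, and lift it to the Lie algebra of $\bP$. By the lemma, the lift generates unipotent elements of the algebraic group $\bX\rtimes\Aut(\bX)$. These act unipotently on $W$. So the graph of $\sigma$ over $\exp(\C\hat X)$ consists of unipotent elements of $\bE$, and all the $\chi_j$ are trivial on $\exp(\C\hat X)$.

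Thus $\fu\cap\operatorname{Lie}\bH$ has codimension at most one in $\fu$. It is stable under conjugation, and the forms $du_j|_\fu=d\chi_j|_\fu$ vanish on it. An additive character is determined by its restriction to the unipotent radical. Hence the $u_j$ are multiples of one character defined over $\R$. This proves Theorem \ref{thm:tech}. \qed

\subsection{The main results}

\begin{proof}[Proof of Theorem \ref{thm:1}]
For large $k$ the map $j^k_0$ is injective on $\bG$. By Theorem \ref{thm:tech}, $H=j^k_0\Aut(M,0)$ is exponential-algebraic. In particular it is closed.

It remains to see that the inverse of $j^k_0$ is continuous. The Taylor coefficients $h_\alpha$ are continuous on $H$, and $H$ is the union of the closed sets $\{|h_\alpha|\le n^{|\alpha|}\text{ for all }\alpha\}$. By Baire's theorem one of them has an interior point. Composing with a fixed automorphism, we find that every element of $H$ has a neighborhood whose members are holomorphic and uniformly bounded on a fixed polydisc. On a smaller polydisc they depend continuously on their jets.
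\end{proof}

Theorem \ref{thm:2} follows from Propositions \ref{prop:fields} and \ref{prop:CR}, the topology being identified by Theorem \ref{thm:1}.

\begin{proof}[Proof of Corollary \ref{cor:3}]
(1) Let $G^0$ be the identity component of the Lie group $\bG(\R)$. The group $H_0=H\cap G^0$ has finite index in $H$. By \eqref{eq:def} it is closed and normal in $G^0$, with abelian quotient. So $\pi_0(H_0)$ is a quotient of the finitely generated abelian group $\pi_1(G^0/H_0)$.

(2) Let $\Gamma$ contain $\Z^l$ as a normal subgroup of finite index. Induce to $\Gamma$ the representation of $\Z^l$ by translations of $\R^l$, written as matrices of size $l+1$. The result is faithful, $\bG^\circ\cong\C^l$, and $\Gamma\cap\bG^\circ$ is a lattice in $\R^l$. A lattice is defined by equations $e^{2\pi iu_j}=1$, so Theorem \ref{thm:2} applies.

(3) Let $\fh$ be a real Lie algebra. Take a faithful representation, by Ado's theorem, and add the representation of $\fh/[\fh,\fh]=\R^l$ by translations. Let $\bG$ be the smallest algebraic group whose Lie algebra contains $\fh$. Then $[\bG,\bG]$ has Lie algebra $[\fh,\fh]_\C$. The second summand defines a homomorphism $u$ from $\mathbf A=\bG/[\bG,\bG]$ to $\C^l$, and exponentiating the image of $\fh_\C$ gives a holomorphic section $\varsigma$ of $u$. The kernel of $g\mapsto[g]\,\varsigma(u([g]))^{-1}\in\mathbf A$ has Lie algebra $\fh_\C$. It is a common kernel of holomorphic characters, because $z\mapsto(e^z,e^{\sqrt2z})$ is injective on $\C$. Its real points have Lie algebra $\fh$, so they are Zariski dense and form an exponential-algebraic group.
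\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
By Theorem \ref{thm:tech} we have $u_j=\lambda_ju$, with $u$ defined over $\R$. We may assume that $u\ne0$. Put $H_1=H\cap\bG^\circ$. The subgroup $H_2=H_1\cap\ker u$ is real algebraic, so it has finitely many components. If $du(X)\ne0$ for some $X\in\operatorname{Lie}H$, then $H_1=H_2\exp(\R X)$ has finitely many components too.

Otherwise $H_2$ is open in $H_1$, and $u(\bH)$ is countable. The image of $\bG^\circ$ under $((a_j),u)$ is $\mathbf T\times\C$ for a subtorus $\mathbf T$. Hence
\[
 u(\bH)=\{s\in\C:(e^{-\lambda_js})_j\in\mathbf T\}.
\]
This is the kernel of a nontrivial holomorphic homomorphism from $\C$ to a torus, so it is cyclic. Thus $H_1/H_2$ is cyclic, and $\pi_0(H)$ is finite or contains $\Z$ with finite index.

Finally, let $M$ be the hypersurface of Example \ref{ex}, whose stability group is infinite. Let $h_s=\exp sX$ be a one-parameter subgroup of $\Aut(M,0)$, with $X$ a formal field. By the proof of Theorem \ref{thm:1}, the $h_s$ with $s$ small are uniformly bounded on a fixed polydisc. The identity
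\[
 \Big(\int_0^\epsilon dh_s\,ds\Big)X=h_\epsilon-\id,
\]
in which the matrix is invertible at $0$ for small $\epsilon$, shows that $X$ converges. By the example, $X=0$. So $\Aut(M,0)$ is discrete.
\end{proof}

\end{document}
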